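\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\om{\omega}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{dfn}[subsubsection]{Definition}
\newtheorem{rmk}[subsubsection]{Remark}

\title{Hermitian ALE instantons and Bach-flat K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Eguchi-Hanson metric, with reversed orientation, is shown to be the only
Ricci-flat ALE four-manifold which is Hermitian and non-K\"ahler. This is the
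Hermitian case of a conjecture of Bando, Kasue and Nakajima. The same method shows
that a compact Bach-flat K\"ahler surface whose scalar curvature changes sign is
geometrically ruled, with a metric of Calabi type. This settles the remaining case
of LeBrun's classification. Both proofs study the Hirzebruch-Jung chains preserved
by the extremal vector field.
\end{abstract}

\maketitle

\section{Introduction}

This paper treats two classification problems for Einstein four-manifolds which
are conformally K\"ahler. A metric on a four-manifold $M$ is \emph{Bach-flat} if it
is a critical point, for compactly supported variations, of the Weyl functional
$$
g\longmapsto \int_M |W_g|^2\,dv_g .
$$
Conformally Einstein metrics are Bach-flat. Derdzi\'nski \cite{de} proved a converse
for K\"ahler surfaces: a Bach-flat K\"ahler metric $g$ is extremal, and $h=s^{-2}g$ is
Einstein wherever the scalar curvature $s$ of $g$ is not zero. Suppose that $M$ is
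compact and that $s$ is not constant. If $s>0$, then $h$ is a compact Hermitian
Einstein metric, and LeBrun \cite{l1} showed that it is the Page metric or the
Chen-LeBrun-Weber metric \cite{clw}. We will be concerned with the cases where $s$
has zeros.

The first case is that of an orbifold on which $s$ vanishes at a single point. The
metric $h$ is then Ricci-flat and asymptotically locally Euclidean (ALE): its end is
asymptotic to $\R^4/\Gamma$, for a finite group $\Gamma$ acting freely on $S^3$.
Kronheimer \cite{kr} classified the hyperk\"ahler ALE spaces, and a conjecture going
back to Bando, Kasue and Nakajima \cite{bkn} predicts that every simply connected
Ricci-flat ALE four-manifold is one of them, up to orientation. Nakajima \cite{na}
proved it under a spin hypothesis. Hermitian metrics are a natural place to look for
a counterexample, because the Kerr, Taub-bolt and Chen-Teo instantons are Hermitian
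and not hyperk\"ahler \cite{bg}. M.~Li classified the Hermitian instantons which are
not ALE \cite{li2}. In the ALE case he showed that only the Eguchi-Hanson metric
occurs when $\Gamma\subset SU(2)$ \cite{li1}. Araneda and Lucietti \cite{al} reached
the same conclusion for toric metrics. To the best of my knowledge, the general case
has remained open.

In the second case $M$ is smooth and $s$ changes sign. LeBrun \cite{l2} proved that
$M$ is then a possibly blown-up ruled surface, cut by the hypersurface $\{s=0\}$ into
two Poincar\'e-Einstein manifolds. Examples on geometrically ruled surfaces are due
to Hwang and Simanca \cite{hs} and to T\o{}nnesen-Friedman \cite{tf}; see also
\cite{dm}. LeBrun's theorem does not say which ruled surfaces occur, and in
particular whether they can be non-minimal. There are many candidates, since Tipler
\cite{ti} constructed extremal metrics of non-constant scalar curvature on iterated
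blow-ups of parabolic ruled surfaces, in classes which are not small on every
exceptional curve.

Before stating the results we fix some terminology.

\begin{dfn}
A \emph{gravitational instanton} is a complete, connected, non-compact Ricci-flat
four-manifold with curvature in $L^2$. It is \emph{Hermitian non-K\"ahler} if the
metric is Hermitian for some complex structure and if $W^+\not\equiv0$ for the complex
orientation.
\end{dfn}

\begin{theointro}\label{thA}
A Hermitian non-K\"ahler ALE gravitational instanton is homothetic to the
Eguchi-Hanson space, with the orientation opposite to the hyperk\"ahler one.
\end{theointro}

\begin{rmk}
No assumption is made on $\Gamma$ or on the isometry group. The proof starts from
Li's compactification theorem, which is recalled as Theorem~\ref{li}.
\end{rmk}

\begin{theointro}\label{thB}
Let $(M,J,g)$ be a compact connected Bach-flat K\"ahler surface whose scalar curvature
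changes sign. Then $M=\P(\cO\oplus L)$, where $L$ is a line bundle on a compact
Riemann surface $\Sigma$ and
$$
\deg L>\max(0,\chi(\Sigma)).
$$
Conversely, each of these surfaces carries exactly one such metric, up to scaling and
automorphisms. It is given by the Calabi ansatz \eqref{ansatz}, \eqref{profile}.
\end{theointro}

\begin{rmk}
The metrics of Theorem~\ref{thB} come from the construction used in \cite{hs} and
\cite{tf}. The new statement is that there are no others.
\end{rmk}

Together with the work of Li and LeBrun, these results give two complete lists.

\begin{theointro}\label{thC}
\begin{enumerate}
\item A Hermitian non-K\"ahler gravitational instanton is a Kerr metric, a Chen-Teo
metric, the Taub-bolt metric, or the Taub-NUT or Eguchi-Hanson metric with reversed
orientation.
\item A compact connected Bach-flat K\"ahler surface is K\"ahler-Einstein, or
scalar-flat, or conformal to the Page or Chen-LeBrun-Weber metric, or one of the
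surfaces of Theorem~\ref{thB}.
\end{enumerate}
\end{theointro}

\subsection{Example}
The oriented manifold $\C\P^2\# k\overline{\C\P}{}^2$ carries a Bach-flat K\"ahler
metric for $k\leq 8$, by the existence of conformally K\"ahler Einstein metrics
\cite{clw}. It carries one for $k\geq10$, by the scalar-flat metrics of Rollin and
Singer \cite{rs}. We can decide the remaining value.

\begin{theointro}\label{thD}
No Bach-flat K\"ahler surface is orientedly diffeomorphic to
$\C\P^2\#9\overline{\C\P}{}^2$.
\end{theointro}

\subsection{Strategy}
We use the picture of extremal surfaces on which \cite{ti} is built, following
\cite{rs}. There the extremal vector field rotates the fibres of a ruling, and the
surface is the resolution of an orbifold of Calabi type. Each special fibre consists
of two dual Hirzebruch-Jung strings joined by a $(-1)$-curve, which is the only large
curve of the fibre. In \cite{ti} this picture serves to construct metrics by gluing.
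Here it serves to obstruct them, and no gluing analysis is needed.

The Einstein constant of $s^{-2}g$ is given by a formula of Derdzi\'nski. We evaluate
it at every zero of the extremal vector field, and not only at the extrema of $s$.
After normalization this gives
$$
t^3+\sigma t+\mu=0,
$$
where $t=s/12$, $\sigma$ is the sum of the two weights of the vector field at the
zero, and $\mu$ is a constant. The weights along a string obey the Hirzebruch-Jung
recursion, so this equation constrains the self-intersection numbers. Suppose for
instance that $s$ changes sign on a surface with a special fibre. Then the component
which crosses $\{s=0\}$ is a $(-1)$-curve, the string below it contains no
$(-2)$-curve, and the string above it is too short to be the dual one.

More work is needed when an extremum of $s$ is an isolated point, as it is for the
compactification of an ALE space. We then use the Duistermaat-Heckman formula and, in
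the toric case, an inequality of Donaldson \cite{do}. The circle action on the
compactification was already the main tool of \cite{li1}, and our description of the
orbits is that of Orlik and Wagreich \cite{ow} and Karshon \cite{ka}.

\subsection{Plan of the paper}
Section~\ref{secchains} describes the chains of invariant curves and derives the
equation at the fixed points. Theorem~\ref{thA} is proved in Section~\ref{secale} and
Theorem~\ref{thB} in Section~\ref{seccompact}. The last section contains the proofs of
Theorems~\ref{thC} and~\ref{thD}, and two examples.

\section{Hirzebruch-Jung chains and Bach-flat metrics}\label{secchains}

In this section $(M,J,g)$ is a compact connected extremal K\"ahler surface with
non-constant scalar curvature $s$. It is smooth, except that we allow one isolated
orbifold point, at which $s$ is minimal. We write $r$ for the Ricci tensor and
$\Delta=\operatorname{tr}\Hess$. A subscript $0$ on a symmetric tensor denotes its
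trace-free part.

\subsection{The Bach-flat equation}
Set
$$
\beta=s\,r_0+2\Hess_0 s,\qquad \kappa=s^3+6s\Delta s-12|\nabla s|^2 .
$$

\begin{prop}[\cite{de}, see also \cite{l2}]\label{derd}
A K\"ahler metric in complex dimension two is Bach-flat if and only if it is extremal
and $\beta=0$. In that case $s^{-2}g$ is Einstein on $\{s\neq0\}$, with scalar
curvature $\kappa$.
\end{prop}

The following reformulation is also well known.

\begin{lemma}\label{kappa}
The extremal metric $g$ is Bach-flat if and only if $\kappa$ is constant.
\end{lemma}

\begin{proof}
Since $J\nabla s$ is a Killing field, we have
\begin{equation}\label{bochner}
d\Delta s=-2r(\nabla s,\cdot).
\end{equation}
Hence
$$
d\kappa=3s^2ds+6\Delta s\,ds-12s\,r(\nabla s,\cdot)-24\Hess s(\nabla s,\cdot)
=-12\beta(\nabla s,\cdot).
$$
The tensor $\beta$ is symmetric, trace-free and $J$-invariant, so its eigenvalues are
of the form $c,c,-c,-c$. It therefore vanishes wherever it has a kernel. As
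$\nabla s\neq0$ on a dense set, the lemma follows.
\end{proof}

Put $t=s/12$ and $K=J\nabla t$, and let $T$ be the closure of the flow of $K$ in the
isometry group. It is a torus of dimension one or two. If $T$ is a circle, we rescale
$g$ so that the minimal period of $K$ is $2\pi$. With $\mu=-\kappa/12^3$, the
Bach-flat condition says that
\begin{equation}\label{main}
|\nabla t|^2-\tfrac12\,t\Delta t=t^3+\mu\qquad\text{with $\mu$ constant.}
\end{equation}

\subsection{Chains}\label{subchains}
We recall some standard facts on the gradient flow of $t$; see \cite{ow}, \cite{cs}
and \cite{ka}.

The function $t$ is Morse-Bott, and its critical submanifolds are complex. At a
critical point $p$, the Hessian of $t$ has two real eigenvalues, each of multiplicity
two. They are the \emph{weights} of $K$ at $p$. We denote their sum by
$$
\sigma(p)=\tfrac12\Delta t(p).
$$
The minimum $t_-$ and the maximum $t_+$ are attained on connected sets $F_-$ and
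$F_+$, each of which is a point or a curve. Every other critical point is an isolated
\emph{saddle}, with weights $(-k,k')$ where $k,k'>0$. Exactly one complex orbit of $K$
arrives at a saddle from below, and exactly one leaves it upwards. The closures of
these orbits are rational curves, which $K$ rotates with angular speeds $k$ and $k'$.
The angular speed is called the weight of the curve.

\begin{dfn}
A \emph{chain} is a sequence of rational curves $E_1,\dots,E_m$, each the closure of a
non-trivial complex orbit of $K$, such that $E_i$ goes up from a critical point
$p_{i-1}$ to a critical point $p_i$, with $p_0\in F_-$ and $p_m\in F_+$. We write $k_i$
for the weight of $E_i$, and
$$
\sigma_i=\sigma(p_i),\qquad d_i=-c_1(M)\cdot E_i .
$$
\end{dfn}

Each saddle lies on exactly one chain, and
\begin{equation}\label{saddle}
\sigma_i=k_{i+1}-k_i\qquad(0<i<m).
\end{equation}
The number $d_i$ is an integer when $E_i$ avoids the orbifold point. If moreover $E_i$
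is smooth, then $E_i^2=-d_i-2$.

If $\dim T=2$, then $M$ is toric, $F_\pm$ are points, and the chains are the two
halves of the toric boundary. If $T$ is a circle, the weight of an orbit is the order
of its isotropy group, and the two weights at a smooth fixed point are coprime
integers. In particular:
\begin{itemize}
\item if $F_\pm$ is a curve, then $\sigma(F_\pm)=\mp1$, and all the orbits adjacent to
it have weight $1$;
\item if $F_\pm$ is a smooth point with weights $\mp(a,b)$, then the orbits adjacent to
it have weight $1$, except for two axes, of weights $a$ and $b$.
\end{itemize}

\begin{lemma}\label{degree}
If $E_i$ avoids the orbifold point, then $\sigma_i-\sigma_{i-1}=d_ik_i$. In
particular,
\begin{equation}\label{hj}
k_{i-1}+k_{i+1}=(d_i+2)\,k_i\qquad(1<i<m).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bochner}, the Ricci form $\rho$ satisfies
$\rho(\nabla t,K)=-\frac12d\Delta t(\nabla t)$. Integrate along a gradient line and
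over one period $2\pi/k_i$ of $K$. This gives
$\int_{E_i}\rho=-2\pi(\sigma_i-\sigma_{i-1})/k_i$, which is the first formula. The
second follows from \eqref{saddle}.
\end{proof}

When $T$ is a circle, let $2\pi\ell(t)$ be the area of the symplectic quotient at level
$t$. By the Duistermaat-Heckman formula (\cite{dh}, \cite[Section 2]{ka}), the function
$\ell$ is continuous, piecewise affine and positive on $(t_-,t_+)$. It is affine
between critical values. If $F_\pm$ is a curve, then its area is $2\pi\ell(t_\pm)$, and
\begin{equation}\label{slope}
\ell'=\pm F_\pm^2\qquad\text{near }t_\pm .
\end{equation}
If $F_-$ is a point, then $\ell(t_-)=0$. If $F_+$ is a point with weights $(-a,-b)$,
then
\begin{equation}\label{DH}
\ell(t)=\frac{t_+-t}{ab}-\sum_{t(p)>t}\frac{t(p)-t}{k_pk'_p},
\end{equation}
where the sum is over the saddles $p$, with weights $(-k_p,k'_p)$.

\subsection{The equation at the fixed points}

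\begin{prop}\label{fixed}
Suppose that $g$ is Bach-flat. At every critical point of $t$,
\begin{equation}\label{cubic}
t^3+\sigma t+\mu=0 .
\end{equation}
If $F_\pm$ is a curve, then
\begin{equation}\label{curve}
(3t_\pm^2\mp1)\,\ell(t_\pm)=t_\pm\;c_1(M)\cdot F_\pm .
\end{equation}
\end{prop}

\begin{proof}
The first formula is \eqref{main} at a point where $\nabla t=0$. In the directions
tangent to a critical curve we have $\Hess t=0$, so that
$\Hess_0t=-\frac{\sigma}{2}g$. The equation $\beta=0$ then gives $t\,r_0=\sigma g$ in
these directions, that is $t\,r=(3t^2+\sigma)g$. Integrating the Ricci form over the
curve yields \eqref{curve}.
\end{proof}

\section{Hermitian ALE instantons}\label{secale}

This section contains the proof of Theorem~\ref{thA}. We first determine the circle
action on the compactification, and then identify the metric.

\subsection{The compactification}

\begin{theo}[Li \cite{li1}]\label{li}
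Let $(X,h)$ be a Hermitian non-K\"ahler ALE gravitational instanton. Then
$M=X\cup\{q\}$ is a compact complex orbifold, modelled at $q$ on $\C^2/\Gamma$, where
$\Gamma\subset U(2)$ acts freely on $S^3$. It carries a Bach-flat K\"ahler orbifold
metric $g$ such that $s(q)=0$, $s>0$ on $X$, and $h=s^{-2}g$.
\end{theo}

Thus $F_-=\{q\}$ and $t_-=0$. Evaluating \eqref{main} at $q$ gives $\mu=0$. By
\eqref{cubic}, every critical point $p\neq q$ satisfies
\begin{equation}\label{sqrt}
\sigma(p)<0,\qquad t(p)=\sqrt{-\sigma(p)} .
\end{equation}

\begin{lemma}\label{hopf}
The torus $T$ is a circle. Among the orbits which leave $q$, the number of those with
weight greater than $1$ is zero, two or three. If it is two, the two weights are equal.
\end{lemma}

\begin{proof}
Since $s(q)=0$, the equation $\beta=0$ gives $\Hess_0t=0$ at $q$. The Hessian itself is
not zero, because a non-zero Killing field is determined by its $1$-jet at a point. So
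the flow of $K$ is scalar multiplication in normal coordinates at $q$. It is periodic
near $q$, and therefore everywhere.

Let $Z$ be the group of scalar matrices in $\Gamma$, so that $T=U(1)/Z$. The orbits
which leave $q$ correspond to the points of $\C\P^1/\overline\Gamma$, where
$\overline\Gamma=\Gamma/Z\subset SO(3)$. The stabilizer $\Gamma_l$ of a line
$l\subset\C^2$ acts faithfully on $l$. Hence the corresponding orbit has isotropy group
$\Gamma_l/Z$, which is the stabilizer of $l$ in $\overline\Gamma$. Now
$\C\P^1/\overline\Gamma$ has no cone point if $\overline\Gamma$ is trivial, two cone
points of the same order if it is cyclic and non-trivial, and three cone points
otherwise.
\end{proof}

\subsection{The chains}

\begin{lemma}\label{short}
Every chain has at most two curves. If it has two, then $k_1>k_2$, and its saddle lies
at the level $\sqrt{k_1-k_2}$.
\end{lemma}

\begin{proof}
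By \eqref{saddle} and \eqref{sqrt}, the weights decrease strictly along a chain.
Suppose that $m\geq3$. As $t(p_2)>t(p_1)$, formula \eqref{sqrt} gives
$\sigma_2<\sigma_1$, so $d_2\leq-1$ by Lemma~\ref{degree}. Then $k_1+k_3\leq k_2$ by
\eqref{hj}, which contradicts $k_1>k_2$. The last assertion is \eqref{sqrt}.
\end{proof}

\begin{prop}\label{topcurve}
The maximum $F_+$ is a curve.
\end{prop}

\begin{proof}
Suppose that $F_+$ is a point, with weights $(-a,-b)$ where $1\leq a\leq b$. Put
$N=a+b$, so that $t_+=\sqrt N$. Call a chain \emph{special} if its first weight is
greater than $1$. By Lemma~\ref{short}, every chain which contains a saddle is special,
and so is every chain whose last weight is greater than $1$.

Let $k$ and $k'$ denote the first and last weights of a special chain, so that $k=k'$
if it has no saddle. Since $\ell(0)=0$, formula \eqref{DH} gives
\begin{equation}\label{closing}
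\frac{\sqrt{N}}{ab}=\sum_{\text{special chains}}\frac{\sqrt{k-k'}}{kk'} .
\end{equation}
In particular special chains exist. By Lemma~\ref{hopf} there are two or three of them.

Suppose that there are two. They have the same first weight $k$, and their last weights
are $a$ and $b$. Hence $k\geq b\geq a$, and \eqref{closing} reads
$$
k\sqrt{a+b}=b\sqrt{k-a}+a\sqrt{k-b}.
$$
By the Cauchy-Schwarz inequality, $k^2\leq b(k-a)+a(k-b)$. This is the same as
$(k-a)(k-b)+ab\leq0$, which is false.

Suppose that there are three, and let $\nu$ be the number of those with $k'=1$. Each of
these $\nu$ chains has a saddle, at the level $\sqrt{k-1}<\sqrt N$. Therefore
$2\leq k\leq N$. The function $\sqrt{k-1}/k$ is decreasing for $k\geq2$, so
\eqref{closing} gives $\sqrt N/(ab)\geq\nu\sqrt{N-1}/N$. Equivalently,
\begin{equation}\label{three}
\nu^2a^2b^2(N-1)\leq N^3 .
\end{equation}
There are three possibilities.
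\begin{itemize}
\item If $a=b=1$, then $\nu=3$, and \eqref{three} says that $9\leq8$.
\item If $a=1<b$, then $\nu=2$, and \eqref{three} says that $4\leq(1+1/b)^3$. But the
right-hand side is at most $27/8$.
\item If $a>1$, then $\nu=1$. As $a$ and $b$ are coprime, $(a-1)(b-1)\geq2$, that is
$ab\geq N+1$. The left-hand side of \eqref{three} is then at least
$N^3+N^2-N-1>N^3$.
\end{itemize}
Each of them is contradictory.
\end{proof}

\subsection{Identification of the metric}

\begin{proof}[Proof of Theorem~\ref{thA}]
By Proposition~\ref{topcurve} we have $\sigma(F_+)=-1$, so $t_+=1$. By
Lemma~\ref{short}, a saddle would lie at a level at least $1$. Hence there is none, and
$X$ is diffeomorphic to the normal bundle of $F_+$. The curve $F_+$ is homeomorphic to
the orbit space $\C\P^1/\overline\Gamma$, so it is a sphere.

Let $n=F_+^2$. Then $\ell(t)=nt$ by \eqref{slope}, and $c_1(M)\cdot F_+=n+2$. Equation
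\eqref{curve} becomes $2n=n+2$, so $n=2$. Thus $X$ is simply connected, with Euler
characteristic $2$ and signature $1$, and $\Gamma=\{\pm1\}$.

The eta invariant of $\R\P^3$ is zero, because it has an orientation-reversing
isometry. The Gauss-Bonnet and signature formulas for Ricci-flat ALE spaces \cite{na}
therefore give
$$
\frac1{8\pi^2}\int_X\big(|W^+|^2+|W^-|^2\big)=2-\frac12,\qquad
\frac1{12\pi^2}\int_X\big(|W^+|^2-|W^-|^2\big)=1 .
$$
It follows that $W^-=0$. The bundle $\Lambda^-$ is then flat, and $h$ is hyperk\"ahler
for the opposite orientation. By Kronheimer's classification \cite{kr}, a hyperk\"ahler
ALE space with group $\{\pm1\}$ is the Eguchi-Hanson space.
\end{proof}

\section{Compact surfaces}\label{seccompact}

We now prove Theorem~\ref{thB}. The surface $M$ is smooth, $g$ is Bach-flat and
$t_-<0<t_+$. We will show that $F_-$ and $F_+$ are curves and that there is no saddle.

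\subsection{The shape of the chains}
As $\sigma(F_-)>0$ and $t_-<0$, equation \eqref{cubic} shows that $\mu>0$. Hence $0$ is
a regular value of $t$, and at every critical point
$$
\sigma=\varphi(t),\qquad\text{where }\varphi(t)=-t^2-\frac{\mu}{t}.
$$
The function $\varphi$ is strictly increasing on $(-\infty,0)$. It is negative and
strictly concave on $(0,\infty)$.

Each chain contains exactly one curve which meets $\{t=0\}$. We denote it by $E_j$.

\begin{lemma}\label{shape}
Every chain has the following properties.
\begin{enumerate}
\item $0<\sigma_0<\dots<\sigma_{j-1}$, and $d_i\geq1$ for $i<j$. Moreover
$\sigma_i<0$ for $i\geq j$, and
$$
k_1<\dots<k_j>\dots>k_m .
$$
\item If $1<j<m$, then
$$
d_j=-1,\qquad k_j=k_{j-1}+k_{j+1},\qquad
k_{j+1}\geq k_{j-1}+\sigma_{j-2}>k_{j-1}.
$$
\item If $1<j<m-1$, then $m=j+2$, and
$$
d_{j+1}=0,\qquad k_{j+1}=k_{j-1}+k_{m},\qquad \sigma_m<\sigma_{m-1}.
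$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the properties of $\varphi$, formula \eqref{saddle}
and Lemma~\ref{degree}.

Suppose that $1<j<m$. By \eqref{hj} and (1), the integer $d_j+2$ lies strictly between
$0$ and $2$. So $d_j=-1$ and $k_j=k_{j-1}+k_{j+1}$. Consequently
$$
k_{j+1}=\sigma_{j-1}=\sigma_{j-2}+d_{j-1}k_{j-1}\geq\sigma_{j-2}+k_{j-1}.
$$

Suppose in addition that $j+1<m$. Then \eqref{hj} gives
$$
(d_{j+1}+1)\,k_{j+1}=k_{j-1}+k_{j+2}.
$$
Both terms on the right are positive and smaller than $k_{j+1}$. So $d_{j+1}=0$ and
$k_{j+1}=k_{j-1}+k_{j+2}$. In particular $\sigma_{j+1}=\sigma_j$. The strict concavity
of $\varphi$ now forces $\sigma_{j+2}<\sigma_{j+1}$, that is $d_{j+2}\leq-1$. If we had
$j+2<m$, then \eqref{hj} would give $k_{j+1}+k_{j+3}\leq k_{j+2}$, contrary to (1).
Hence $m=j+2$.
\end{proof}

\begin{prop}\label{maxcurve}
If $F_+$ is a curve, then $j=1$ for every chain, and a chain which contains a saddle
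has $k_1>1$. If $F_-$ is also a curve, there is no saddle.
\end{prop}

\begin{proof}
Here $T$ is a circle, $k_m=1$ and $\sigma_m=-1$. Suppose that $j>1$, and apply
Lemma~\ref{shape}. If $m=j$, then $k_m>1$ by (1). If $m=j+1$, then $k_m>1$ by (2). In
the remaining case, (1) and (3) give $-1<\sigma_{m-1}<0$, which is impossible for an
integer. So $j=1$, and $k_1>k_m=1$ as soon as $m\geq2$. If $F_-$ is a curve, then
$k_1=1$, and hence $m=1$.
\end{proof}

\subsection{The case of an isolated minimum}
We reduce this case to toric geometry. The first part of the next proof is the
standard analysis of surfaces with a $\C^*$-action \cite{ow}.

\begin{lemma}\label{toric}
If $F_-$ is a point, then $g$ is invariant under an effective Hamiltonian action of a
two-dimensional torus containing $T$.
\end{lemma}

\begin{proof}
We may assume that $T$ is a circle. The orbits which leave $F_-$ fill a Zariski open
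set isomorphic to $\C^2$, on which $\C^*$ acts linearly \cite{cs}. So $M$ is rational.
We claim that it is a toric surface.

Suppose that $F_+$ is a point, so that all the fixed points are isolated. The action
descends to a minimal model, which is $\C\P^2$ or a Hirzebruch surface, and its fixed
points there are again isolated. On this model $\C^*$ lies in a two-dimensional
algebraic torus of automorphisms. Each of the blow-ups which lead back to $M$ is centred
at an isolated fixed point of $\C^*$. Such a point is fixed by the whole torus, so the
torus lifts to $M$.

Suppose that $F_+$ is a curve. By Proposition~\ref{maxcurve}, a chain which contains a
saddle starts along one of the two coordinate axes of $\C^2$. Blow up the minimum
repeatedly, following the Euclidean algorithm for its weights, until it becomes a
curve. The resulting surface $\widetilde M$ is ruled over $\C\P^1$. It has two fixed
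sections, and its fibres are the chains. Only the two fibres which contain the axes can
be reducible. Contracting $(-1)$-curves in them, we reach a Hirzebruch surface on which
the two sections and these two fibres form a toric boundary. The surface
$\widetilde M$ is recovered by blowing up nodes of this boundary. It is therefore
toric, and the action of the torus descends to $M$.

By Calabi's theorem \cite{ca}, the identity component of the isometry group of $g$ is a
maximal compact subgroup of $\mathrm{Aut}_0(M)$. It therefore has rank two, and we take
a maximal torus containing $T$.
\end{proof}

The next lemma holds for every extremal toric surface.

\begin{lemma}\label{monotone}
Let $C$ and $C'$ be adjacent curves in the boundary of an extremal toric surface, with
$C^2\geq0$. Then the scalar curvature is non-increasing along $C'$ as one moves away
from $C\cap C'$.
\end{lemma}

\begin{proof}
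Let $P$ be the moment polygon. On each edge, let $d\nu$ be the measure normalized by
the lattice. For a smooth function $u$ on $P$, Donaldson's integration by parts
\cite{do} gives
$$
2\int_{\partial P}u\,d\nu-\int_Psu=\int_P\sum_{i,l}H^{il}\,\partial_i\partial_lu,
$$
where $H$ is the Gram matrix of the generators of the torus. By uniform approximation,
the left-hand side is non-negative for every convex piecewise affine function $u$.

Choose lattice coordinates $(x,y)$ in which $P$ lies in the first quadrant, $C$
corresponds to the edge $\{0\}\times[0,y_0]$, and $C'$ lies over $\{y=0\}$. The other
edge adjacent to $C$ has inward normal $(-C^2,-1)$. As $C^2\geq0$, it follows that
$$
P=\{0\leq y\leq y_0,\ 0\leq x\leq w(y)\}
$$
for a concave piecewise affine function $w$. Take $u=x-w(y)/2$. This function is
convex, and its integral over each horizontal slice of $P$ is zero. On the left edge,
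$u=-w/2$ and $d\nu=dy$. On an edge of the graph $x=w(y)$, we have $u=w/2$ and
$d\nu=dy/c$ for some integer $c\geq1$. Hence $\int_{\partial P}u\,d\nu\leq0$. Since $s$
is affine on $P$,
$$
\frac{\partial s}{\partial x}\int_0^{y_0}\frac{w^3}{12}\,dy=\int_Psu
\leq2\int_{\partial P}u\,d\nu\leq0 .
$$
So $\partial s/\partial x\leq0$, as required.
\end{proof}

\begin{prop}\label{mincurve}
The minimum $F_-$ is a curve.
\end{prop}

\begin{proof}
Suppose that it is a point. By Lemma~\ref{toric} the metric is toric. The two arcs of
the toric boundary which go from $F_-$ to $F_+$ are chains $(E_i)$ and $(E'_i)$ of
smooth curves. We use primes for the data of the second one. Then
$\sigma_0=k_1+k'_1$.

If $j=1$, then $d_1k_1=\sigma_1-\sigma_0<-k_1$. So $d_1\leq-2$, that is $E_1^2\geq0$.
By Lemma~\ref{monotone}, the function $t$ does not increase along $E'_1$, which is
absurd. Therefore $j\geq2$, and similarly $j'\geq2$. By Proposition~\ref{maxcurve},
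$F_+$ is a point.

Remove the two curves $E_m$ and $E'_{m'}$, which meet at $F_+$. The remaining curves of
the boundary form a string
$$
E_{m-1},\dots,E_1,E'_1,\dots,E'_{m'-1},
$$
and their classes are a basis of $H_2(M,\R)$ \cite{fu}. By Lemma~\ref{shape}, each half
of this string consists, starting from the middle, of at least one curve of
self-intersection $\leq-3$, followed by nothing, by a $(-1)$-curve, or by a
$(-1)$-curve and a $(-2)$-curve.

We claim that the intersection form is negative semi-definite. Write a class in this
basis. Bound the cross term between two adjacent curves of self-intersection $\leq-3$ by
$2xx'\leq x^2+x'^2$. Bound the cross term between a $(-1)$-curve, with coefficient $y$,
and one of its neighbours, with coefficient $x$, by $2xy\leq 2x^2+y^2/2$. These bounds
use the square of a coefficient with a total factor at most $1$ for a $(-1)$-curve, $2$
for a $(-2)$-curve, and $3$ for any other curve. This proves the claim. It contradicts
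$[\om]^2>0$, where $\om$ is the K\"ahler form.
\end{proof}

\subsection{The case of an isolated maximum}

\begin{prop}\label{nomaxpoint}
The maximum $F_+$ is a curve.
\end{prop}

\begin{proof}
By Proposition~\ref{mincurve}, $T$ is a circle, and every chain has $k_1=1$ and
$\sigma_0=1$. By Lemma~\ref{shape}(1), a chain which contains a saddle has $j>1$.
Suppose that $F_+$ is a point, with weights $(-a,-b)$ where $1\leq a\leq b$.

\emph{Step 1: at least four chains contain a saddle.}
The curve $F_-$ is homeomorphic to the orbit space, which is a weighted projective
line. So it is a sphere. By \eqref{curve} we have $c_1(M)\cdot F_-<0$, and hence
$F_-^2\leq-3$. Comparing \eqref{slope} with \eqref{DH}, we find
$$
\sum_{\text{chains}}\ \sum_{i=1}^{m-1}\frac1{k_ik_{i+1}}=\frac1{ab}-F_-^2>3 .
$$
It is enough to show that each chain contributes at most $1$. For $i<j$ we have
$1/(k_ik_{i+1})\leq1/k_i-1/k_{i+1}$, and this settles the case $j=m$. If $1<j<m$, the
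terms with $i\leq j-2$ add up to at most $1-1/k_{j-1}$. By Lemma~\ref{shape},
$$
\frac1{k_{j-1}k_j}+\frac1{k_jk_{j+1}}=\frac1{k_{j-1}k_{j+1}},
$$
and if $m=j+2$,
$$
\frac1{k_{j-1}k_{j+1}}+\frac1{k_{j+1}k_m}=\frac1{k_{j-1}k_m}.
$$
In both cases the remaining terms add up to $1/(k_{j-1}k_m)\leq1/k_{j-1}$.

\emph{Step 2: a chain which contains a saddle and has $k_m=1$ has weights
$(1,3,2,1)$.}
Parts (1) and (2) of Lemma~\ref{shape} exclude $m=j$ and $m=j+1$. So $m=j+2$ and
$k_{j+1}=k_{j-1}+1$. Part (2) now gives $\sigma_{j-2}\leq1=\sigma_0$, which forces
$j=2$. Hence $k_3=2$ and $k_2=3$.

Let $\nu$ be the number of these chains. The only chains with $k_m>1$ are those which
end along an axis of weight greater than $1$. By Step~1, we have $\nu\geq4$ if
$a=b=1$, $\nu\geq3$ if $a=1<b$, and $\nu\geq2$ if $a>1$.

\emph{Step 3: these chains leave no area at level zero.}
Each of them has two saddles in $\{t>0\}$, with weights $(-3,2)$ and $(-2,1)$. Both
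have $\sigma=-1$. Their levels $u<v$ are thus two roots of $t^3-t+\mu$, so that
$u^2+uv+v^2=1$. It follows that
$$
3(u+3v)^2-16=(v-u)(13u+11v)>0,\qquad\text{that is}\qquad
\frac u6+\frac v2>\frac{2}{3\sqrt3}.
$$
On the other hand $t_+<\sqrt{a+b}$, by \eqref{cubic} and $\mu>0$. Formula \eqref{DH}
gives
$$
0<\ell(0)<\frac{\sqrt{a+b}}{ab}-\frac{2\nu}{3\sqrt3}.
$$
In the three cases of Step~2, the first term on the right is at most $\sqrt2$,
$\sqrt3/2$ and $1/2$ respectively. The subtracted term is at least $8/(3\sqrt3)$,
$2/\sqrt3$ and $4/(3\sqrt3)$ respectively. The right-hand side is negative in each
case, a contradiction.
\end{proof}

\subsection{Identification of the metric}\label{subcalabi}

\begin{proof}[Proof of Theorem~\ref{thB}]
By Propositions~\ref{maxcurve}, \ref{mincurve} and \ref{nomaxpoint}, the sets $F_\pm$
are curves and there is no saddle. The orbits are then the fibres of a $\C\P^1$-bundle
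with two disjoint sections. So $M=\P(\cO\oplus L)$ over $\Sigma=F_+$, where $L$ is the
normal bundle of $F_+$. Put $n=\deg L$ and $\chi=\chi(\Sigma)$. Then
$c_1(M)\cdot F_\pm=\chi\pm n$.

We first determine the K\"ahler class. Write $t_+=x$, $t_-=-y$ and
$\ell_\pm=\ell(t_\pm)$. Equations \eqref{cubic}, \eqref{curve} and \eqref{slope} read
\begin{equation}\label{system}
\begin{gathered}
\mu=x-x^3=y+y^3,\qquad \ell_+=\ell_-+n(x+y),\\
(3y^2+1)\ell_-=y(n-\chi),\qquad (3x^2-1)\ell_+=x(n+\chi).
\end{gathered}
\end{equation}
The solutions $x,y>0$ of $x-x^3=y+y^3$ are parametrized by $\lambda=y/x\in(0,1)$, with
$x^2=(1-\lambda)/(1+\lambda^3)$. Set
\begin{align*}
A&=(1+\lambda^3)(3x^2-1)=2-3\lambda-\lambda^3,\\
B&=(1+\lambda^3)(3y^2+1)=1+3\lambda^2-2\lambda^3 .
\end{align*}
The second and third equations of \eqref{system} determine $\ell_\pm$. The last one
becomes
$$
\chi\,(1+\lambda^3)(B+\lambda A)=n\big((1+\lambda)AB-(1+\lambda^3)(B-\lambda A)\big).
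$$
Here $B+\lambda A=(1-\lambda)(1+\lambda)^3$, and the right-hand side is equal to
$n(1+\lambda)^3(1-2\lambda-2\lambda^3+\lambda^4)$. So this equation is equivalent to
\begin{equation}\label{R}
\chi=nR(\lambda),\qquad
R(\lambda)=1-\frac{\lambda}{1-\lambda}-\frac{3\lambda^3}{1+\lambda^3}.
\end{equation}
The function $R$ decreases strictly from $1$ to $-\infty$ on $(0,1)$. Since
$\ell_->0$, we have $n>\chi$. Then $n(1-R(\lambda))>0$, so $n>0$.

Conversely, if $n>\max(0,\chi)$, then \eqref{R} has exactly one solution. So
\eqref{system} has exactly one solution with $x,y>0$, and it satisfies
$\ell_+>\ell_->0$. The fibre has area $2\pi(x+y)$, and the negative section has area
$2\pi\ell_-$. The K\"ahler class of the normalized metric is therefore determined by
$M$. An extremal metric is unique in its class up to automorphisms \cite{bb}, and this
proves uniqueness.

It remains to construct the metric. Take the solution of \eqref{system}, and let
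$\ell(t)=\ell_0+nt$ be the affine function with values $\ell_-$ at $-y$ and $\ell_+$ at
$x$. Let $g_\Sigma$ have constant curvature and area $2\pi$, with K\"ahler form
$\om_\Sigma$. Let $\theta$ be a connection form on the unit circle bundle of the normal
bundle of the negative section, with $d\theta=n\om_\Sigma$. The Calabi ansatz is
\begin{equation}\label{ansatz}
g=\ell\,g_\Sigma+\frac{\ell}{f}\,dt^2+\frac f\ell\,\theta^2,\qquad -y<t<x .
\end{equation}
It defines a smooth K\"ahler metric on $M$ provided that $f>0$ on $(-y,x)$,
$f(t_\pm)=0$ and $f'(t_\pm)=\mp2\ell_\pm$. It satisfies
$$
s=\frac{2\chi-f''}{\ell},\qquad |\nabla t|^2=\frac f\ell,\qquad
\Delta t=\frac{f'}{\ell}.
$$
We choose
\begin{equation}\label{profile}
f(t)=\mu\ell_0+2\mu nt+\chi t^2-2\ell_0t^3-nt^4 .
\end{equation}
Then $s=12t$, and
\begin{equation}\label{ode}
f-\tfrac12tf'=(t^3+\mu)\,\ell,
\end{equation}
which is \eqref{main}. Using $t_\pm^3+\mu=\pm t_\pm$ and \eqref{system}, we get
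$$
f(t_\pm)=t_\pm\big((\pm1-3t_\pm^2)\ell_\pm+t_\pm(\chi\pm n)\big)=0 .
$$
Equation \eqref{ode} then gives $f'(t_\pm)=\mp2\ell_\pm$. Its right-hand side is
positive on $[-y,x]$. So $f(0)>0$, and $f/t^2$ is strictly increasing on $[-y,0)$ and
strictly decreasing on $(0,x]$. Hence $f>0$ on $(-y,x)$. The metric \eqref{ansatz} is
thus smooth and extremal, and its scalar curvature changes sign. It is Bach-flat by
Lemma~\ref{kappa}.
\end{proof}

\section{Applications and examples}

\subsection{The two lists}

\begin{proof}[Proof of Theorem~\ref{thC}]
Li \cite{li2} proved that a Hermitian non-K\"ahler gravitational instanton without
Euclidean volume growth is a Kerr, Chen-Teo, Taub-bolt or reversed Taub-NUT metric. An
instanton with Euclidean volume growth is ALE \cite{bkn}, and Theorem~\ref{thA}
applies. This proves (1).

Consider now a compact Bach-flat K\"ahler surface. If $s$ is constant, then $s\,r_0=0$
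by Proposition~\ref{derd}, so the metric is Einstein or scalar-flat. If $s$ is not
constant, then by \cite[Theorem A]{l2} it is everywhere positive or it changes sign. In
the first case $s^{-2}g$ is a Hermitian Einstein metric which is not K\"ahler, so it is
the Page or the Chen-LeBrun-Weber metric \cite{l1}. The second case is
Theorem~\ref{thB}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thD}]
Such a surface is simply connected, with signature $-8$ and $c_1^2=0$. The surfaces of
Theorem~\ref{thB} and the Page metric have signature $0$, and the Chen-LeBrun-Weber
metric has signature $-1$. By Theorem~\ref{thC}, the metric is K\"ahler-Einstein or
scalar-flat. In both cases $c_1^2=0$ forces it to be Ricci-flat. A simply connected
Ricci-flat K\"ahler surface is a K3 surface, which has signature $-16$.
\end{proof}

\subsection{First example}
Let $\Sigma$ have genus two, and let $L$ have degree six. The solution of \eqref{R} is
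$\lambda=1/2$, and
$$
x=\frac23,\qquad y=\frac13,\qquad \mu=\frac{10}{27},\qquad \ell(t)=4+6t .
$$
The Bach-flat metric of Theorem~\ref{thB} is \eqref{ansatz} with
$$
f(t)=\frac{40}{27}+\frac{40}{9}\,t-2t^2-8t^3-6t^4 .
$$

\subsection{Second example}
One of the examples in \cite{ti} is a blow-up of the product of $\C\P^1$ and an
elliptic curve. It has one special fibre, with self-intersection numbers
$(-3,-1,-2,-2)$, and it carries extremal metrics of non-constant scalar curvature.
Suppose that one of them were Bach-flat with $s$ changing sign. The $(-1)$-curve would
cross $\{s=0\}$, with the $(-3)$-curve below it, and the weights would be $(1,3,2,1)$.
The values of $\sigma$ along the chain would be
$$
1,\quad 2,\quad -1,\quad -1,\quad -1 .
$$
The last three critical levels would then be three distinct positive roots of
$t^3-t+\mu$. This is impossible, because the roots of this polynomial add up to zero.

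\end{document}
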